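# KPZ exponents for non-convex growth equations at fixed asymmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study one-dimensional growth equations $\partial_t h=\partial_x^2h+\varepsilon F(\partial_xh,\partial_x^2h,\eta)$ driven by a smooth random field $\eta$ of finite range. We assume that the noise switches off at the slopes $\pm1$ and that the averaged velocity is strictly convex or concave. The function $F$ itself need not be convex, and no invariant measure is known. For every sufficiently small *fixed* $\varepsilon$, we prove that the height fluctuates on the scale $t^{1/3}$ and that perturbations spread on the scale $t^{2/3}$, for all slopes outside a set of small measure. We also prove that the roughness exponent is at most $1/2$ for general uniformly parabolic growth laws, at any coupling.

## 1 Introduction

Kardar, Parisi and Zhang [KPZ86] predicted that an interface governed by a local law
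$$
\partial_t h=\mathbf F(\partial_xh,\partial_x^2h,\eta),\qquad x\in\mathbb R, \tag{1.1}
$$
has height fluctuations of order $t^{1/3}$ and correlation length of order $t^{2/3}$. The only requirement should be that the macroscopic velocity depends nonlinearly on the slope.

One way to approach this is to introduce a small parameter,
$$
\mathbf F(p,q,e)=q+\varepsilon F(p,q,e), \tag{1.2}
$$
and to send $\varepsilon$ to zero while rescaling space and time. Limits of such tuned families are what the framework of Erhard and Hairer [EH19] is designed for. They describe the interface up to times that are a fixed power of $1/\varepsilon$, and leave open the long-time behaviour of any single member of the family.

In this article we keep $\varepsilon$ fixed and establish both exponents as $t\to\infty$. A model covered by our result is
$$
\partial_th=\big(1+\varepsilon A(\partial_xh)\big)\partial_x^2h+\varepsilon\,\eta\,\big(1-(\partial_xh)^2\big), \tag{1.3}
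$$
where $A$ is any smooth function and $\eta$ has non-zero mean but may take both signs. Its nonlinearity is then convex in some places and concave in others. The precise statements are Theorems 2.3 and 2.6.

### 1.1 Discussion

Erhard and Hairer point out that proofs of universality tend to depend on special features of a model, and ask for methods that survive perturbations. For KPZ behaviour, the available approaches fall into three groups.

- *Tuning a parameter with the scale.* This leads to the KPZ equation, see for instance [BG97, GJ14, HQ18, AC24]. Its exponents were obtained in [BQS11].
- *Using an explicit invariant measure.* Apart from exact formulae, the main tool is the coupling method [CG06, BS10, BKS12, LNS23]. Its recent general version by Kołodziejek, Sorensen and Zeng [KSZ26] assumes product invariant measures and a convexity property of each local update.
- *Using optimal paths.* For convex Hamiltonians the exponents are conjectured in [BK18]. For rotationally invariant first-passage percolation, a power saving in the variance is proved in [BSS26]. According to [KSZ26, Sec. 1.1], preliminary preprints of Armstrong and of Bou-Rabee, Yang and Zhang announce convergence to the directed landscape for certain first- and last-passage models. These models are all defined by an extremum over paths.

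Without any of these features much less is known. For a broad class of monotone growth rules, Chatterjee [Cha23] proved a variance bound of order $t/\log t$. To our knowledge, Theorem 2.6 is the first proof of the exponents $1/3$ and $2/3$ at fixed parameters for models with neither a known invariant measure nor a convex variational structure.

### 1.2 Strategy

Write $\sigma$ for the size of the height fluctuations and $W$ for the distance over which perturbations spread. The exponents follow from the two relations $\sigma^2\approx W$ and $W^2\approx\sigma t$, as in [CG06, BS10]. Classically, the first comes from the invariant measure and the second from convexity.

For the bound $\sigma^2\lesssim W$ we use translation invariance. Gaussian integration by parts expresses correlations of the slope through an antisymmetric functional of two diffusions. By exchangeability, nothing is contributed after they meet. This cancellation was used by Gu and Quastel [GQ24] to prove invariance of white noise for the stochastic Burgers equation, and the exchange argument goes back to [KM59]. We observe that for any law (1.1) the contribution before the meeting time is bounded, uniformly in $t$.

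The main new step concerns the second relation. The difference of two solutions solves the linearised equation with a quadratic remainder, which has no sign. We show that the remainder has a sign *in the mean*, when integrated against the Green's function of the linearised equation.

This is delicate because the Green's function depends on all the noise, and the integral may be carried by rare events. Every error must therefore be small relative to the integral itself. We achieve this with a Harnack inequality in the spirit of Wang [Wan97] and a bound on the effect of resampling the noise in one cell.

**Remark 1.1.** We do not identify a limiting distribution. The matching upper bounds hold for most slopes, and we cannot prescribe the slope. The sharp exponents also require small $\varepsilon$ and a restricted range of slopes (Assumption 2.4).

### 1.3 Structure of the article

Section 2 introduces the models and states the results. Section 3 proves the roughness bound and Section 4 proves convexity in the mean. Sections 5 and 6 derive the upper and lower bounds.

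### 1.4 Notation

For functions of space, a prime denotes $\partial_x$. Subscripts $p,q,e$ denote partial derivatives of $F$ or $\mathbf F$, and other subscripts on fields indicate time. We write $u=h'$. The $L^n$ norm of a random variable is $\|\cdot\|_n$, and $e^{s\Delta}$ is the heat semigroup. The final time $t$ is a positive integer, and a *slab* is a time interval $[k,k+1]$. Constants $c,C>0$ may change from line to line and never depend on $t$. Appendix A lists the main symbols.

## 2 A framework for growth equations

**Convention.** We fix an even non-negative $\varrho\in C_c^\infty((-\frac12,\frac12))$ of integral one, and a bounded smooth function $f$ with bounded derivative. Let $(\xi_k)_{k\ge-1}$ be independent white noises on $\mathbb R$, and let $\mathscr F_k=\sigma(\xi_i:i<k)$. We set
$$
\eta(s,\cdot)=\eta_k=\varrho*f(\varrho*\xi_k)\quad\text{for }s\in[k,k+1),\qquad \zeta=\varrho*\tanh(\varrho*\xi_{-1}).
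$$
These fields and all their spatial derivatives are bounded by deterministic constants. Their values at $x$ depend only on the white noise in $(x-1,x+1)$.

**Definition 2.1.** A *growth law* is a smooth function $\mathbf F:\mathbb R^3\to\mathbb R$ whose derivatives of order at least one are bounded and which satisfies $\inf\mathbf F_q>0$. Given $\theta\in\mathbb R$ and $\delta\in[0,1]$, we denote by $h=h^\theta$ the solution to (1.1) with
$$
h_0(x)=\theta x+\delta\int_0^x\zeta(y)\,dy .
$$

We use the following standard facts [LSU68]. There is a unique solution whose spatial derivatives are bounded on bounded time intervals. It is smooth on each slab and depends smoothly on the data and on $\eta$. The bounds on the derivatives of $u$ over a slab depend only on $\sup|u|$ over that slab and the preceding one, or on the initial data for the first slab. Indeed, $u$ and $u'$ solve divergence form equations with bounded coefficients, so the De Giorgi–Nash estimate applies to $u'$, followed by Schauder estimates.

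**Definition 2.2.** The linearisation of (1.1) at $h$ is $\partial_s-\mathcal L$, where
$$
\mathcal L=a\,\partial_x^2+b\,\partial_x,\qquad a=\mathbf F_q(u,u',\eta),\quad b=\mathbf F_p(u,u',\eta).
$$
Its evolution operators are $P_{s,t}v(x)=\mathsf E_{t,x}v(X_s)$, where the *characteristic path* $X$ is a diffusion run backwards in time from $(t,x)$. Here $\mathsf P$ and $\mathsf E$ refer to the path in a fixed environment, whereas $\mathbb P$ and $\mathbb E$ average over everything.

For the path started from $(t,0)$, we write $\rho_s$ for the law of $X_s$ under $\mathsf P$, and $\mathcal X=X_0$. Finally,
$$
\bar x=\mathbb E\mathcal X,\qquad W_n=1+\|\mathcal X-\bar x\|_n,\qquad G(x)=h_t(x)-h_0(x+\bar x),\qquad G=G(0).
$$

The measure $\rho_0$ is the derivative of $h_t(0)$ with respect to $h_0$. Thus $\mathcal X$ plays the role of a second class particle. The field $G(x)$ is stationary, so $G$ has the same law as $h_t(-\bar x)$, the height along the characteristic direction.

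Since $a$ and $b$ are bounded, the displacement of $X$ over a bounded time interval has Gaussian tails, uniformly in the environment. For functions $v$ of at most exponential growth, Duhamel's formula reads
$$
v_t(0)=\rho_0(v_0)+\int_0^t\rho_s\big((\partial_s-\mathcal L)v\big)\,ds. \tag{2.1}
$$

Our first result needs neither smallness nor convexity.

**Theorem 2.3.** *For every growth law, uniformly over $\theta$, $\delta$, $t$ and $x,y,\lambda\in\mathbb R$,*
$$
\mathbb E\exp\big(\lambda[h_t(x)-h_t(y)-\theta(x-y)]\big)\le e^{C\lambda^2|x-y|}. \tag{2.2}
$$
*Moreover, for every even $n\ge 2$,*
$$
\|G-\mathbb EG\|_n\le C_nW_n^{1/2}. \tag{2.3}
$$

For the sharp exponents we make the following assumption.

**Assumption 2.4.** The law is given by (1.2), where $F$ is smooth with bounded derivatives of all orders at least one, and:

1. $F(1,0,e)$ and $F(-1,0,e)$ do not depend on $e$.
2. The function $H(p)=\mathbb EF(p,0,\eta_0(0))$ satisfies $H''\neq0$ on $[-1,1]$.

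**Remark 2.5.** The first condition confines the slope to $[-1,1]$, as the exclusion rule does for particle systems. It resembles the pinning condition of [DK17]. The second condition concerns only the averaged velocity of a flat interface.

By Lemma 4.1, only the values of $F$ on a bounded set matter, so boundedness of the derivatives can be arranged by a cutoff. In example (1.3) one has $H(p)=(1-p^2)\,\mathbb E\eta_0(0)$.

**Theorem 2.6.** *Under Assumption 2.4, there is $\varepsilon_0>0$ with the following property. Fix $\varepsilon\in(0,\varepsilon_0]$, $\delta\in(0,\varepsilon]$ and a compact interval $I\subset(-1+\delta,1-\delta)$ of positive length. Then there are $c,C>0$ such that the following hold for all large $t$.*

1. *The height satisfies*
$$
c\,t^{2/3}\le\int_I\operatorname{Var}h^\theta_t(-\bar x)\,d\theta\le C\,t^{2/3}.
$$
2. *For every $\theta\in I$ one has $\operatorname{Var}\mathcal X\ge c\,t^{4/3}$. For every $n$ one has $\int_IW_n\,d\theta\le C_nt^{2/3}$.*
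3. *For $1\le K\le ct^{1/12}$ and all $\theta\in I$ outside a set of measure at most $C/K$,*
$$
cK^{-8}t^{2/3}\le\operatorname{Var}h^\theta_t(-\bar x)\le CKt^{2/3},\qquad c\,t^{4/3}\le\operatorname{Var}\mathcal X\le K^2t^{4/3}.
$$

*The upper bounds also hold for flat initial data, $\delta=0$.*

**Remark 2.7.** The exceptional set may depend on $t$. Take $t=2^k$ and $K=k^2$, and apply the Borel–Cantelli lemma. For almost every $\theta$, along dyadic times, the two variances are then $t^{2/3}$ and $t^{4/3}$ up to powers of $\log t$.

## 3 The roughness bound

In this section we prove Theorem 2.3. Let $\mathscr D_{k,z}$ denote the Malliavin derivative with respect to $\xi_k(z)$, see [Nua06]. We introduce the antisymmetric bracket
$$
\{A,A^*\}=\sum_k\int\mathscr D_{k,z}A\;\partial_z\mathscr D_{k,z}A^*\,dz .
$$
Linearising (1.1) gives
$$
\begin{aligned}
\mathscr D_{k,z}G(x)&=\mathsf E_{t,x}\int_k^{k+1}\mathbf F_e(s,X_s)\,\mathscr D_{k,z}\eta_k(X_s)\,ds,\qquad 0\le k<t,\\
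\mathscr D_{-1,z}G(x)&=\delta\,\mathsf E_{t,x}\int_{x+\bar x}^{X_0}\mathscr D_{-1,z}\zeta(y)\,dy,
\end{aligned} \tag{3.1}
$$
where $\mathbf F_e$ is evaluated along $h$. For fixed $t$, the variables $G(x)$ and $G'(x)$ are bounded, and so is the $H^1(dz)$ norm of (3.1).

If $\Phi$ is a smooth function of finitely many values of $G(\cdot)$, then
$$
\mathbb E[G'(x)\Phi]=\mathbb E\{G(x),\Phi\}. \tag{3.2}
$$
To see this, let $g_n$ and $\phi_n$ be the symmetric Wiener chaos kernels of $G(x)$ and $\Phi$. Changing $x$ translates all arguments of $g_n$, so $G'(x)$ has kernels $-\sum_i\partial_ig_n$. Both sides of (3.2) therefore equal $-\sum_n n\cdot n!\,\langle\partial_1g_n,\phi_n\rangle$.

**Lemma 3.1.** *Almost surely, for $x>y$ and $R=(x-y)/4-1$,*
$$
|\{G(x),G(y)\}|\le C\Big(e^{-c(x-y)}+\sum_{z\in\{x,y\}}\mathsf P_{t,z}\big(|X_0-z-\bar x|\ge R\big)\Big).
$$
*In particular the bracket is bounded by a constant.*

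*Proof of Theorem 2.3.* Let $Z=G(x)-G(y)$, which is centred. By (3.2), for smooth $\phi$,
$$
\mathbb E[Z\phi(Z)]=\mathbb E\Big[\phi'(Z)\int_y^x\{G(z),Z\}\,dz\Big]. \tag{3.3}
$$
Take $\phi(z)=e^{\lambda z}$. Then $M(\lambda)=\mathbb Ee^{\lambda Z}$ satisfies $|M'|\le C|\lambda||x-y|M$, whence $M\le e^{C\lambda^2|x-y|}$. The same bound holds for $\delta\int_{y+\bar x}^{x+\bar x}\zeta$, since $\zeta$ is bounded, centred and of finite range. The Cauchy–Schwarz inequality gives (2.2).

Now take $\phi(z)=z^{n-1}$. By Hölder's and Minkowski's inequalities, Lemma 3.1 and stationarity,
$$
\|Z\|_n^2\le C_n\int_{\mathbb R}\Big(e^{-c|z|}+\mathbb P\big(|\mathcal X-\bar x|\ge|z|/4-1\big)^{2/n}\Big)dz\le C_nW_n .
$$
The last step is Markov's inequality. Translations of white noise are mixing, so $G(x)$ converges weakly in $L^n$ to $\mathbb EG$ as $x\to\infty$. Taking $y=0$, weak lower semicontinuity of the norm gives (2.3). ∎

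It remains to prove the lemma.

*Proof of Lemma 3.1.* Let $X,X^*$ be independent paths in the same environment, started from $(t,x)$ and $(t,y)$. The kernel $\Pi_k(z,z^*)=\{\eta_k(z),\eta_k(z^*)\}$ is bounded and antisymmetric, and vanishes for $|z-z^*|\ge2$. The same is true of $\Pi_{-1}$, defined using $\zeta$. By (3.1), the bracket equals $\sum_{k=-1}^{t-1}\mathsf EA_k$, where
$$
\begin{aligned}
A_k&=\int_k^{k+1}\!\!\int_k^{k+1}\mathbf F_e(s,X_s)\,\mathbf F_e(s^*,X^*_{s^*})\,\Pi_k(X_s,X^*_{s^*})\,ds\,ds^*\qquad(k\ge0),\\
A_{-1}&=\delta^2\int_{x+\bar x}^{X_0}\int_{y+\bar x}^{X_0^*}\Pi_{-1}(z,z^*)\,dz^*dz .
\end{aligned}
$$

Let $S_s=X_s-X_s^*$, and let $\tau$ be the largest zero of $S$ in $[0,t]$, with $\tau=-\infty$ if there is none. By the strong Markov property, the two paths are exchangeable at times below $\tau$. Exchanging them reverses the sign of $A_k$. Hence $\mathsf E[A_k;\tau\ge k+1]=0$ for $k\ge0$.

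On $\{\tau<k+1\}$, the variable $A_k$ vanishes unless one of the paths moves by at least $S_{k+1}/2-1$ during the slab. So for any fixed $\Lambda>0$,
$$
|\mathsf EA_k|\le C\,\mathsf E[Y_{k+1};\tau<k+1],\qquad Y_s=e^{-\Lambda S_{s\vee\tau}} .
$$

Choose $\Lambda$ so that $2\Lambda^2\inf a-2\Lambda\sup|b|\ge1$. By Itô's formula, $Y_s-\int_s^tY_r\mathbf 1_{r>\tau}\,dr$ is a submartingale as $s$ decreases. Therefore
$$
\int_0^t\mathsf E[Y_s;\tau<s]\,ds\le\mathsf EY_0 .
$$
Since $Y$ itself is a submartingale, we also have for $s\in[k,k+1]$
$$
\mathsf E[Y_{k+1};\tau<k+1]\le\mathsf E[Y_s;\tau<s]+\mathsf P(k\le\tau<k+1).
$$
Integrating over $s$ and summing over $k$ yields $\sum_{k\ge0}|\mathsf EA_k|\le C\,\mathsf EY_0$. Exchangeability also gives $\mathsf P(\tau\ge0)\le2\mathsf P(S_0\le0)$, so that
$$
\sum_{k\ge0}|\mathsf EA_k|\le C\,\mathsf E\min(1,e^{-\Lambda S_0}).
$$

Finally, let $J,J^*$ be the two intervals of integration in $A_{-1}$. The integral over $(J\cap J^*)^2$ vanishes by antisymmetry. Every other contributing pair lies within distance $2$ of an endpoint of $J$ or $J^*$. Thus $|A_{-1}|\le C\mathbf 1_{\operatorname{dist}(J,J^*)<2}$.

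If both $|X_0-x-\bar x|$ and $|X_0^*-y-\bar x|$ are less than $R$, then $S_0\ge(x-y)/2$ and $A_{-1}=0$. This proves the claim. ∎

## 4 Convexity in the mean

From now on Assumption 2.4 is in force, $\delta\le\varepsilon$, and $|\theta|+\delta\le1$. Replacing $h$ by $-h$ if necessary, we assume that
$$
\kappa:=\min_{[-1,1]}H''>0 .
$$
In this section constants do not depend on $\varepsilon$, which is taken sufficiently small.

**Lemma 4.1.** *For all integers $k\ge0$, $i\ge1$ and all $s\in[k,k+1]$,*
$$
|u_s|\le1,\qquad|\partial_x^iu_s|\le C_i,\qquad|u_s'|+|u_s-u_k|\le C\sqrt\varepsilon . \tag{4.1}
$$

*Proof.* One has $(\partial_s-\mathcal L)u=\varepsilon F_e\eta'$. By Assumption 2.4(1), the right hand side is $O(|u\mp1|+|u'|)$. The maximum principle gives $|u|\le1$, and the second bound follows from the facts recalled in Section 2.

Consequently $(\partial_s-\partial_x^2)u=O(\varepsilon)$. Duhamel's formula over a time interval of length $T=1/\varepsilon$ gives $|u'|\le C(T^{-1/2}+\varepsilon T^{1/2})$. For $s<T$ we use $|u_0'|\le C\varepsilon$ instead. The same formula over $[k,s]$ then bounds $u_s-u_k$. ∎

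The first two bounds hold, with different constants, for any solution started at an integer time from data satisfying them. They imply that on each slab $a-1$ and $b$ are $O(\varepsilon)$, together with their derivatives.

We compare $h$ with a second interface $\tilde h$, and write
$$
\tilde u=\tilde h',\qquad D=\tilde h-h,\qquad w=D'.
$$
The objects $\mathcal L$, $P$ and $\rho$ always refer to $h$.

**Assumption 4.2.** There are constants $\alpha,r\ge0$ such that the following hold.

1. The field $\tilde h_k$ is $\mathscr F_k$-measurable, $\tilde u$ satisfies (4.1), $D_0(0)$ is deterministic, and $\|w_0\|_{C^2}\le r$.
2. One has $\partial_s\tilde h=\tilde h''+\varepsilon F(\tilde u,\tilde u',\eta)+J$, with $J$ bounded and $|J'|\le\varepsilon\alpha$.
3. We are given a smooth $\varphi:\mathbb R\to\mathbb R$ whose derivative $g$ is positive and satisfies $|g'|\le\mu g$ and $|g''|\le\mu^2g$, where $\mu=\kappa\varepsilon/16$.
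4. Either $J\equiv0$ and $\alpha=0$, or $g\equiv1$.

We set
$$
V=\sqrt{g(D)}\,w,\qquad Q=\int_0^t\rho_s(V_s^2)\,ds,\qquad\mathcal B=r^2\rho_0(g(D_0)),\qquad\mathcal Q=Q+\mathcal B+\alpha^2t .
$$

**Theorem 4.3.** *Under Assumption 4.2,*
$$
\mathbb E\varphi(D_t(0))-\mathbb E\rho_0(\varphi(D_0))\ \ge\ \frac{\kappa\varepsilon}8\,\mathbb EQ+\mathbb E\int_0^t\rho_s(J)\,ds-\mathbb E\mathcal B-\alpha^2t. \tag{4.2}
$$

*Proof.* Taylor's formula gives $(\partial_s-\mathcal L)D=\varepsilon B+J$, where
$$
B=\int_0^1(1-\lambda)\big(F_{pp}w^2+2F_{pq}ww'+F_{qq}(w')^2\big)\,d\lambda ,
$$
with the derivatives of $F$ evaluated at $(u+\lambda w,u'+\lambda w',\eta)$. By (4.1), both $B$ and $B'$ are $O(|w|+|w'|)$. Differentiating in $x$,
$$
|(\partial_s-\mathcal L)w|\le C\varepsilon(|w|+|w'|+\alpha).
$$

The first two derivatives of $\sqrt g$ are $O(\varepsilon\sqrt g)$. Hence $\sqrt{g(D)}\,|w'|\le|V'|+C\varepsilon|V|$, and the product rule gives
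$$
|(\partial_s-\mathcal L)V|\le C\varepsilon(|V|+|V'|+\alpha). \tag{4.3}
$$
Set $U=V^2+\alpha^2$. Since $(\partial_s-\mathcal L)U=2V(\partial_s-\mathcal L)V-2a(V')^2$, we obtain
$$
(\partial_s-\mathcal L)U\le-(V')^2+C\varepsilon U . \tag{4.4}
$$
Applying (2.1) to $V^2$ then yields
$$
\int_0^t\rho_s\big((V')^2\big)\,ds\le\mathcal B+C\varepsilon(Q+\alpha^2t). \tag{4.5}
$$

On the slab $[k,k+1]$, define
$$
\mathfrak b_k=\int_0^1(1-\lambda)F_{pp}(u_k+\lambda w_k,0,\eta_k)\,d\lambda,\qquad Y_k=\mathfrak b_k-\mathbb E[\mathfrak b_k\,|\,\mathscr F_k].
$$
The field $\eta_k$ is independent of $\mathscr F_k$, and $|u_k+\lambda w_k|\le1$. Therefore $\mathbb E[\mathfrak b_k|\mathscr F_k]\ge\kappa/2$. Using (4.1) and $|VV'|\le\sqrt\varepsilon V^2+(V')^2/\sqrt\varepsilon$, we find
$$
g(D)B\ge\Big(\frac\kappa2-C\sqrt\varepsilon\Big)V^2+Y_kV^2-\frac C{\sqrt\varepsilon}(V')^2. \tag{4.6}
$$
The term involving $Y_k$ is handled by the following lemma, which is proved in Section 4.2.

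**Lemma 4.4.** *One has* $\displaystyle\Big|\mathbb E\sum_{k=0}^{t-1}\int_k^{k+1}\rho_s(Y_kV_s^2)\,ds\Big|\le C\varepsilon\,\mathbb E\mathcal Q$.

The chain rule gives
$$
(\partial_s-\mathcal L)\varphi(D)=g(D)(\varepsilon B+J)-a\,g'(D)w^2\ge\varepsilon g(D)B+J-2\mu V^2 .
$$
Apply (2.1) and use (4.5), (4.6) and Lemma 4.4. The left hand side of (4.2) is then at least
$$
\Big(\frac{3\kappa\varepsilon}8-C\varepsilon^{3/2}\Big)\mathbb EQ+\mathbb E\int_0^t\rho_s(J)\,ds-C\sqrt\varepsilon\,(\mathbb E\mathcal B+\alpha^2t).
$$
This implies (4.2) for small $\varepsilon$. ∎

### 4.1 Two deterministic estimates

For $m>0$, define the maximal function
$$
N_k^m(x)=\sup_{s\in[k,k+1]}\ \sup_{y\in\mathbb R}\ e^{-m|x-y|^2}\big(U+(V')^2\big)(s,y).
$$
Our first estimate says that replacing $V^2$ by this maximal function costs only a constant factor.

**Lemma 4.5.** *For each $m>0$ there is $C_m$ such that, for all $\varepsilon$ small enough depending on $m$, almost surely*
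$$
\sum_{k=0}^{t-1}\rho_{k+1}(N_k^m)\le C_m\mathcal Q .
$$

*Proof.* We begin with a gradient bound. If $\partial_sv=\mathcal Lv$, then on each slab $\psi=\sqrt a\,v'$ solves
$$
(\partial_s-\mathcal L)\psi=\Big(b'+\frac{(\partial_s-\mathcal L)\sqrt a}{\sqrt a}\Big)\psi .
$$
The coefficient on the right is $O(\varepsilon)$. At integer times, $\psi$ is multiplied by $1+O(\varepsilon)$. The maximum principle therefore gives
$$
|(P_{\sigma,s}v)'|\le CP_{\sigma,s}|v'|\qquad\text{for }0\le s-\sigma\le1/\varepsilon. \tag{4.7}
$$

Next we prove a Harnack inequality. Fix $s_0<s\le s_0+1/\varepsilon$, and let $z_\sigma$ be the affine path with $z_{s_0}=x$ and $z_s=y$. Put $\Phi(\sigma)=(P_{\sigma,s}U_\sigma)(z_\sigma)$. By (4.4) and (4.7),
$$
\dot\Phi\le P_{\sigma,s}\big(-(V')^2+CU+C|\dot z||VV'|\big)(z_\sigma)\le C(1+\dot z^2)\Phi .
$$
Hence
$$
U_s(y)\le\exp\Big(C(s-s_0)+C\frac{|x-y|^2}{s-s_0}\Big)\,P_{s_0,s}U_{s_0}(x). \tag{4.8}
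$$

We also need a local bound on $V'$. By (4.3), the parabolic $W^{2,1}_p$ estimate with $p>3$ and Sobolev embedding,
$$
|V'(s,y)|\le C\Big(\alpha+\sup_{[(s-1)\vee0,\,s]\times[y-1,y+1]}|V|+\mathbf 1_{s\le1}\|V_0\|_{C^2([y-1,y+1])}\Big). \tag{4.9}
$$
The constant is uniform because $a$ is uniformly close to $1$.

Let $T$ be a large integer, and assume $\varepsilon\le1/(T+3)$. Take $k\ge T+2$, $s\in[k-1,k+1]$ and $s_0\in[k-T-2,k-T-1]$. Write (4.8) with $x^*$ in place of $x$. Integrate it against $P_{s,k+1}(x,dx^*)$ over a ball around $x$ of fixed radius, chosen to have mass at least $1/2$. This gives
$$
U_s(y)\le C_T\,e^{C|x-y|^2/T}\,P_{s_0,k+1}U_{s_0}(x).
$$
Choose $T$ so large that $2C/T\le m$. Together with (4.9), we obtain $N_k^m\le C_mP_{s_0,k+1}U_{s_0}$. Applying $\rho_{k+1}$ and averaging over $s_0$,
$$
\rho_{k+1}(N_k^m)\le C_m\int_{k-T-2}^{k-T-1}\rho_{s_0}(U_{s_0})\,ds_0 .
$$
The sum over these $k$ is at most $C_m(Q+\alpha^2t)$.

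It remains to treat $k<T+2$. By (4.4), $U_s\le C_TP_{0,s}U_0$ for $s\le T+2$, and $U_0\le r^2g(D_0)+\alpha^2$. The function $\log g(D_0)$ is $1$-Lipschitz. Thus $P_{0,s}g(D_0)$ is comparable to $g(D_0)$ at these times. Using (4.9) again,
$$
N_k^m\le C_m\big(r^2P_{0,k+1}g(D_0)+\alpha^2\big).
$$
These terms contribute at most $C_m(\mathcal B+\alpha^2)$. ∎

The second estimate controls the dependence of $\rho_k$ on the interface at time $k$. Its constant does not depend on the remaining time $t-k$.

**Lemma 4.6.** *Let $h_k$ and $h_k+d$ be two profiles, with $d$ bounded, whose slopes satisfy the first two bounds in (4.1). For $\lambda\in[0,1]$, let $\rho^\lambda_s$ be associated with the solution started at time $k$ from $h_k+\lambda d$. Then, for $\chi\in C_b^1$,*
$$
|\partial_\lambda\rho_k^\lambda(\chi)|\le C\varepsilon\,\rho_k^\lambda\big(d^2+(d')^2\big)^{1/2}\,\rho_k^\lambda\big(\chi^2+(\chi')^2\big)^{1/2}.
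$$

*Proof.* By approximation we may take $\chi$ smooth. Let $v=P^\lambda_{k,s}\chi$ and $\hat v=P^\lambda_{k,s}d$. Then $\rho_k^\lambda(\chi)=v_t(0)$, and $\hat v$ is the $\lambda$-derivative of the solution. Differentiating the equation for $v$ in $\lambda$ gives
$$
\partial_\lambda\rho_k^\lambda(\chi)=\varepsilon\int_k^t\rho_s^\lambda\Big(F_{pp}\hat v'v'+F_{pq}(\hat v'v''+\hat v''v')+F_{qq}\hat v''v''\Big)\,ds .
$$
As in (4.4), one has
$$
(\partial_s-\mathcal L^\lambda)v^2\le-(v')^2,\qquad(\partial_s-\mathcal L^\lambda)(v')^2\le-(v'')^2+C(v')^2 .
$$
Applying (2.1) on $[k,t]$ to both inequalities,
$$
\int_k^t\rho_s^\lambda\big((v')^2+(v'')^2\big)\,ds\le C\rho_k^\lambda\big(\chi^2+(\chi')^2\big).
$$
The same holds for $\hat v$ and $d$. The Cauchy–Schwarz inequality concludes the proof. ∎

### 4.2 Averaging over the noise

*Proof of Lemma 4.4.* Note that
$$
N_k^{2m}(y)\le e^{2m|x-y|^2}N_k^m(x).
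$$
For $m$ below an absolute constant, it follows that the Gaussian kernels used below map functions bounded by $N_k^{2m}$ to functions bounded by $CN_k^m$. The same is true for the square roots of these functions. We write $N_k$ for $N_k^m$, and allow $m$ to be halved finitely many times.

*Step 1: replacement by the heat flow.* For $s\in[k,k+1]$, let $V_s^\circ=e^{(s-k)\Delta}V_k$. This field is $\mathscr F_k$-measurable. By (4.3),
$$
(\partial_s-\partial_x^2)V=\big((a-1)V'\big)'+O(\varepsilon)(|V|+|V'|+\alpha).
$$
Duhamel's formula gives
$$
|V-V^\circ|\le C\varepsilon N_k^{1/2},\qquad|V^\circ|+|(V^\circ)'|\le CN_k^{1/2}.
$$
Since $Y_k$ and $Y_k'$ are bounded, the function $\psi_s=Y_k(V_s^\circ)^2$ satisfies $|\psi_s|+|\psi_s'|\le CN_k$. Moreover,
$$
\big(P_{s,k+1}-e^{(k+1-s)\Delta}\big)\psi_s=\int_s^{k+1}P_{\sigma,k+1}(\mathcal L-\partial_x^2)e^{(\sigma-s)\Delta}\psi_s\,d\sigma .
$$
The integrand is bounded by $C\varepsilon(\sigma-s)^{-1/2}N_k$. Since $\rho_s=\rho_{k+1}P_{s,k+1}$, we conclude that
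$$
\int_k^{k+1}\rho_s(Y_kV_s^2)\,ds=\sum_{j\in\mathbb Z}\rho_{k+1}(\chi_j)+O\big(\varepsilon\rho_{k+1}(N_k)\big), \tag{4.10}
$$
where
$$
\chi_j=\int_k^{k+1}e^{(k+1-s)\Delta}\big(\mathbf 1_{[j,j+1)}\psi_s\big)\,ds .
$$
Put $\varpi_j(x)=e^{-c|x-j|^2}$ for a small absolute constant $c$. Then $|\chi_j|+|\chi_j'|\le CN_k(j)\varpi_j$.

*Step 2: resampling.* The function $\chi_j$ depends only on $\mathscr F_k$ and on the restriction of $\xi_k$ to $[j-1,j+2]$. Furthermore, $\mathbb E[\chi_j|\mathscr F_k]=0$.

Replace that restriction by an independent copy, and leave all other noise unchanged. Call the resulting objects $h^*$ and $\rho^*$. Given $\mathscr F_k$, the measure $\rho^*_{k+1}$ is independent of $\chi_j$. Therefore
$$
\mathbb E\rho_{k+1}(\chi_j)=\mathbb E(\rho_{k+1}-\rho_{k+1}^*)(\chi_j).
$$

The difference $h^*-h$ vanishes at time $k$. On $[k,k+1]$ it solves a linear parabolic equation with bounded coefficients and a bounded source supported in $[j-2,j+3]$. So $d=h^*_{k+1}-h_{k+1}$ has Gaussian decay away from $j$. Since $d''$ is bounded, interpolation gives $|d|+|d'|\le C\varpi_j$.

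Apply Lemma 4.6 at time $k+1$, first with $\chi=\varpi_j^2$. As $|\chi|+|\chi'|\le C\varpi_j$, we get
$$
|\partial_\lambda\rho^\lambda_{k+1}(\varpi_j^2)|\le C\varepsilon\rho^\lambda_{k+1}(\varpi_j^2).
$$
By Gronwall's lemma, $\rho^\lambda_{k+1}(\varpi_j^2)\le C\rho_{k+1}(\varpi_j^2)$. A second application, with $\chi=\chi_j$, now gives
$$
|(\rho_{k+1}-\rho^*_{k+1})(\chi_j)|\le C\varepsilon N_k(j)\,\rho_{k+1}(\varpi_j^2).
$$
Finally, $\sum_jN_k(j)\varpi_j^2\le CN_k$. The expectation of (4.10) is thus bounded in absolute value by $C\varepsilon\,\mathbb E\rho_{k+1}(N_k)$. Summing over $k$ and applying Lemma 4.5 proves the claim. ∎

## 5 The upper bounds

In this section and the next, $\varepsilon$ is fixed so small that Theorem 4.3 holds and $\mu\le1/2$. Constants may now depend on $\varepsilon$, $\delta$ and $I$.

**Proposition 5.1.** *For $\delta\in[0,\varepsilon]$, even $n\ge2$ and large $t$, one has $\int_IW_n\,d\theta\le C_nt^{2/3}$.*

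*Proof.* Write $\Psi(\theta)=\mathbb Eh_t^\theta(0)$ and $W=W_n$. For $0<r\le1$ we apply Theorem 4.3 with
$$
\tilde h=h^{\theta\pm r}\mp r\bar x(\theta),\qquad J=0 ,
$$
whenever the slopes involved lie in $[-1+\delta,1-\delta]$. Then $D_0(x)=\pm r(x-\bar x(\theta))$.

First take $g\equiv1$. Since $\mathbb E\rho_0(D_0)=0$, we obtain
$$
\Psi(\theta\pm r)-\Psi(\theta)\mp r\bar x(\theta)\ge-r^2 .
$$
Combine this with the same inequality with the two slopes exchanged. It follows that $\hat x(\theta)=\bar x(\theta)+2\theta$ is non-decreasing. Setting $\Gamma(\theta)=\hat x(\theta+r)-\hat x(\theta-r)$, it also follows that
$$
|\bar x(\theta\pm r)-\bar x(\theta)|\le\Gamma+2,\qquad|\Psi(\theta\pm r)-\Psi(\theta)\mp r\bar x(\theta)|\le r\Gamma+3. \tag{5.1}
$$
Since $|\hat x|\le Ct$, monotonicity gives $\int\Gamma\,d\theta\le Crt$.

By the definition of $G$,
$$
h_t^\theta(0)-\Psi(\theta)=G^\theta-\mathbb EG^\theta+\delta\int_0^{\bar x(\theta)}\zeta .
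$$
Subtract the identities for $\theta\pm r$ and $\theta$. The remaining integral of $\zeta$ runs over an interval of length at most $\Gamma+2$. Thus (2.3) and (5.1) give
$$
\|D_t(0)\|_n\le C\big(W(\theta)^{1/2}+W(\theta\pm r)^{1/2}+\Gamma^{1/2}+r\Gamma+1\big). \tag{5.2}
$$

Next take $\varphi=\ell^n$, where $\ell(z)=\lambda^{-1}\log(1+e^{\lambda z})$. One has
$$
0<\ell'\le\lambda\ell,\qquad|\ell''|\le\lambda\ell',\qquad|\ell'''|\le\lambda^2\ell' .
$$
For $\lambda$ small enough, depending on $n$ and $\mu$, Assumption 4.2(3) therefore holds, and $g\le\mu\varphi$. In particular $\mathcal B\le\frac12\rho_0(\varphi(D_0))$, so Theorem 4.3 yields
$$
\mathbb E\rho_0(\varphi(D_0))\le2\,\mathbb E\varphi(D_t(0)).
$$
Since $z_+\le\ell(z)\le z_++\lambda^{-1}$, this implies
$$
r\,\big\|\big(\pm(\mathcal X-\bar x)\big)_+\big\|_n\le C\big(\|D_t(0)\|_n+1\big).
$$

Now choose $r=t^{-1/3}$ and put $\omega=r^2W$. Using both signs and (5.2), we arrive at
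$$
\omega(\theta)\le C\Big(\omega(\theta)^{1/2}+\omega(\theta+r)^{1/2}+\omega(\theta-r)^{1/2}+r^2\Gamma(\theta)+1\Big).
$$
Here $\int r^2\Gamma\,d\theta\le Cr^3t=C$.

Let $I_j$ be the integral of $\omega$ over the $jr$-neighbourhood of $I$. For large $t$ and $j\le\lceil\log t\rceil$, this neighbourhood lies in $(-1+\delta,1-\delta)$. The Cauchy–Schwarz inequality gives
$$
I_j\le C\big(I_{j+1}^{1/2}+1\big).
$$
Trivially $I_j\le Ct$. Iterating $\lceil\log t\rceil$ times gives $I_0\le C$, as required. ∎

## 6 The lower bounds

We now take $\delta>0$ and fix $\theta\in I$. We vary the law of the initial data by setting
$$
\zeta^\beta=\varrho*\tanh(\beta+\varrho*\xi_{-1}),
$$
which corresponds to the shift $\xi_{-1}\mapsto\xi_{-1}+\beta$. In this section $h^\beta$ denotes the corresponding solution. It also satisfies (4.1). Its mean slope is
$$
\theta_\beta=\theta+\delta\mathfrak m\beta+O(\beta^2),\qquad\mathfrak m=\mathbb E\operatorname{sech}^2(\varrho*\xi_{-1})(0)>0 .
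$$
Put $G^\beta=h_t^\beta(0)-h_0^\beta(\bar x)$, where $\bar x$ keeps its value at $\beta=0$.

For a bounded deterministic function $\psi$, the derivative of $G$ in the direction $\psi$ of $\xi_{-1}$ is, by (3.1),
$$
\mathscr D_\psi G=\delta\,\mathsf E_{t,0}\int_{\bar x}^{X_0}\varrho*\big(\operatorname{sech}^2(\varrho*\xi_{-1})\,(\varrho*\psi)\big)(y)\,dy. \tag{6.1}
$$

**Proposition 6.1.** *For every $\theta\in I$ one has $W_2\ge c\,t^{2/3}$.*

*Proof.* We bound
$$
\mathcal R(\beta)=\mathbb EG^\beta-\mathbb EG-\beta\,\mathbb E\mathscr D_1G
$$
from both sides as $\beta\to0$, with $t$ fixed.

*Step 1: a lower bound from shear invariance.* For $|\nu|\le\varepsilon$, let $\hat h$ be the solution with data $h_0^\beta$ and noise $\eta_k(\cdot-\nu k)$ on the $k$th slab. It has the same law as $h^\beta$. Set $\tilde h_s(x)=\hat h_s(x+\nu s)$. Then
$$
\mathbb E\tilde h_t(0)=\mathbb Eh_t^\beta(0)+\nu t\theta_\beta .
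$$
Assumption 4.2 holds with $g\equiv1$, $r=C|\beta|$, $\alpha=C|\nu|$ and, for $s\in[k,k+1)$,
$$
J=\nu\tilde u+\varepsilon\big[F\big(\tilde u,\tilde u',\eta_k(\cdot+\nu(s-k))\big)-F(\tilde u,\tilde u',\eta_k)\big].
$$
Expanding, we have
$$
J=\nu J_1+O\big(\nu^2+|\nu|(|w|+|w'|)\big),\qquad J_1=u+\varepsilon(s-k)F_e(u,u',\eta_k)\eta_k' .
$$
The field $J_1$ depends neither on $\nu$ nor on $\beta$.

We first identify its contribution by taking $\beta=0$. In that case $D_0=0$, and $w,w'$ are $O(\nu)$ for fixed $t$. By (2.1),
$$
\nu t\theta=\mathbb ED_t(0)=\nu\,\mathbb E\int_0^t\rho_s(J_1)\,ds+O_t(\nu^2).
$$
Hence $\mathbb E\int_0^t\rho_s(J_1)\,ds=t\theta$.

For general $\beta$, the bound (4.5) and Young's inequality give
$$
C|\nu|\int_0^t\rho_s(|w|+|w'|)\,ds\le\frac{\kappa\varepsilon}8Q+C(\beta^2+\nu^2t).
$$
Theorem 4.3 therefore yields
$$
\mathbb Eh_t^\beta(0)-\mathbb Eh_t(0)-\mathbb E\rho_0(D_0)\ge-\nu t(\theta_\beta-\theta)-C\nu^2t-C\beta^2 .
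$$
Take $\nu=-c_1\beta$ with $c_1>0$ small. For small $\beta$, the right hand side is then at least $(ct-C)\beta^2$.

By (6.1) and Taylor's formula for $\tanh$,
$$
\big|\rho_0(D_0)-D_0(\bar x)-\beta\mathscr D_1G\big|\le C\beta^2\,\mathsf E_{t,0}|X_0-\bar x| .
$$
Since $G^\beta-G=h_t^\beta(0)-h_t(0)-D_0(\bar x)$, we conclude that
$$
\liminf_{\beta\to0}\beta^{-2}\mathcal R(\beta)\ge ct-CW_2. \tag{6.2}
$$

*Step 2: an upper bound by a change of measure.* Let $e_0$ be the indicator function of $\{|z-\bar x|\le1\}$. For $j\ge1$, let $e_j$ be that of $\{2^{j-1}<|z-\bar x|\le2^j\}$. By (6.1),
$$
|\mathscr D_{e_j}G|\le C2^j\,\mathsf P_{t,0}\big(|X_0-\bar x|\ge2^{j-1}-1\big). \tag{6.3}
$$
For fixed $t$, this probability decays like $e^{-c_t4^j}$, uniformly in the environment. This justifies the summations and limits that follow.

Shift $\xi_{-1}$ by $\beta$ on one annulus at a time, starting with the innermost. The Cameron–Martin formula gives
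$$
\mathcal R(\beta)=\sum_{j\ge0}\int_0^\beta\mathbb E\big[\mathscr D_{e_j}G\,(M_{j,\gamma}-1)\big]\,d\gamma ,
$$
where
$$
M_{j,\gamma}=e^{\xi_{-1}(\psi)-\|\psi\|_{L^2}^2/2},\qquad\psi=\beta\sum_{i<j}e_i+\gamma e_j .
$$
One has $\|M_{j,\gamma}-1\|_5\le C|\beta|2^{j/2}e^{C\beta^22^j}$. By Hölder's inequality, (6.3) and Chebyshev's inequality,
$$
\limsup_{\beta\to0}\beta^{-2}|\mathcal R(\beta)|\le C\sum_{j\ge0}2^{3j/2}\min\big(1,2^{-j}W_2\big)^{8/5}\le CW_2^{3/2}.
$$
Comparing with (6.2), and using $W_2\ge1$, gives $ct\le CW_2^{3/2}$. ∎

*Proof of Theorem 2.6.* The second item is contained in Propositions 5.1 and 6.1. By Markov's inequality, the set where $W_4>Kt^{2/3}$ has measure at most $C/K$. Since $\operatorname{Var}G\le CW_2$ by (2.3), all the upper bounds follow. They did not use $\delta>0$.

It remains to bound $\operatorname{Var}G$ from below when $W_4\le Kt^{2/3}$. Let $L=\frac12\|\mathcal X-\bar x\|_2$, so that $L\ge ct^{2/3}$. The Paley–Zygmund inequality gives
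$$
\mathbb P(|\mathcal X-\bar x|\ge L)\ge cK^{-4}.
$$

Take $\psi=\mathbf 1_{[\bar x,\bar x+L]}-\mathbf 1_{[\bar x-L,\bar x]}$ in (6.1). The integrand is bounded, non-negative for $y\ge\bar x+1$ and non-positive for $y\le\bar x-1$. So the oriented integral in (6.1) is always at least $-C$.

If $|X_0-\bar x|\ge L$, it is at least $\min(S_+,S_-)-C$. Here $S_\pm$ are the integrals of $\varrho*\operatorname{sech}^2(\varrho*\xi_{-1})$ over the two intervals defining $\psi$. By the finite range of dependence, $\mathbb E|S_\pm-\mathfrak mL|\le C\sqrt L$.

Gaussian integration by parts and the Cauchy–Schwarz inequality now give
$$
\sqrt{2L\operatorname{Var}G}\ \ge\ \mathbb E[G\,\xi_{-1}(\psi)]=\mathbb E\mathscr D_\psi G\ \ge\ cK^{-4}L-C\sqrt L .
$$
For $K\le ct^{1/12}$ with $c$ small, this implies $\operatorname{Var}G\ge cK^{-8}t^{2/3}$, which completes the third item. The lower bound in the first item follows by fixing $K$ so large that the exceptional set has measure at most $|I|/2$. ∎

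## Appendix A Symbol index

| Symbol | Meaning |
|---|---|
| $H$, $\kappa$ | Averaged velocity and its minimal curvature |
| $\mathcal L$, $P_{s,t}$ | Linearised operator and its evolution operators |
| $X$, $\rho_s$, $\mathcal X$ | Characteristic path, its quenched law at time $s$, its endpoint |
| $\bar x$, $W_n$ | Mean of $\mathcal X$, and one plus its centred $L^n$ norm |
| $G$ | Height increment along the characteristic direction |
| $\{\cdot,\cdot\}$ | Antisymmetric bracket of Malliavin derivatives |
| $D$, $w$, $V$ | Height difference, slope difference, weighted slope difference |
| $Q$, $\mathcal B$, $\mathcal Q$ | Integral of $V^2$ along the path, initial term, and $Q+\mathcal B+\alpha^2t$ |
| $N_k^m$ | Maximal function of $V$ and $V'$ on a slab |
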